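\documentclass[journal]{IEEEtran}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\renewcommand{\thetheorem}{\Roman{theorem}}
\renewcommand{\theproposition}{\Roman{proposition}}
\renewcommand{\thelemma}{\Roman{lemma}}
\renewcommand{\thecorollary}{\Roman{corollary}}
\renewcommand{\thedefinition}{\Roman{definition}}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Information Inequalities for Matroid Ports, with Polynomial Lower Bounds for Secret Sharing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A polynomial lower bound is obtained for the information ratio of secret sharing schemes realizing an explicit family of matroid ports. The bound holds for all schemes, linear or not, and for secrets of every length. This settles the question of whether the information ratio of matroid ports is bounded; the lower bounds known previously were constants smaller than 2. Since Shannon-type inequalities give only the bound 1 for a matroid port, it follows that they can underestimate the size of shares by a polynomial factor. The proof combines an inequality for pairs of submodular functions with an averaging argument on a tree, and applies the Zhang--Yeung inequality repeatedly along the tree. Every matroid that is not almost entropic is shown to generate such a family. A consequence for matroid duality is also derived.
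\end{abstract}

\section{Introduction}
\label{sec:intro}

\IEEEPARstart{L}{et} $S,X_1,\ldots,X_n$ be random variables with finite ranges, thought of as a secret and its $n$ shares. Let $\Gamma$ be an \emph{access structure}, that is, a nonempty family of nonempty subsets of $\{1,\ldots,n\}$ closed under taking supersets. The variables form a \emph{secret sharing scheme} for $\Gamma$ if $H(S)>0$, the shares of each set in $\Gamma$ determine $S$, and the shares of every other set are independent of $S$. The \emph{information ratio} $\sigma(\Gamma)$ is the infimum of $\max_i H(X_i)/H(S)$ over all such schemes.

The \emph{port} of a matroid on $\{0,1,\ldots,n\}$ at the element $0$ consists of the subsets of $\{1,\ldots,n\}$ that span $0$. Brickell and Davenport \cite{BD91} proved that an access structure with an ideal scheme (one whose shares are no larger than the secret) is a matroid port, and Seymour \cite{Sey92} proved that the converse is false. Our subject is the question of how badly the converse fails, which has been pursued since \cite{BL08,MP10,BLP08}. In particular, it has not been known whether $\sigma$ is bounded on matroid ports. As recorded in \cite{BF24}, all the lower bounds found so far are constants smaller than 2.

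We adopt the following notation.
\begin{itemize}
\item $[n]=\{1,\ldots,n\}$ and $X_A=(X_i:i\in A)$. Logarithms are natural.
\item $A+i$ and $A-i$ stand for $A\cup\{i\}$ and $A\setminus\{i\}$.
\item For a set function $f$, we put $f(A|B)=f(A\cup B)-f(B)$. Thus $f$ is submodular when $f(i|B)$ is non-increasing in $B\not\ni i$ for each $i$.
\item $\kappa(\Gamma)$ is the best lower bound on $\sigma(\Gamma)$ that Shannon-type inequalities provide. It is defined like $\sigma(\Gamma)$, with polymatroids in place of entropy functions.
\end{itemize}

The simplest form of our result is as follows.

\begin{proposition}[Weak form]\label{prop:main}
For every $L\geq1$ there is an explicit matroid port $\Gamma_L$ on $n=12^L$ participants such that
\[
\sigma(\Gamma_L)\geq 0.98\,n^{1/11000}.
\]
\end{proposition}

The exponent is small, but the fact that it is positive has several consequences.
\begin{enumerate}
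\item The information ratio of matroid ports is unbounded. Mart\'i-Farr\'e and Padr\'o \cite{MP10} showed that $\sigma(\Gamma)<3/2$ forces $\Gamma$ to be a port. Their theorem has no converse, whatever constant is put in place of $3/2$.
\item The rank function of a matroid shows that $\kappa=1$ for its port. Hence $\sigma(\Gamma)/\kappa(\Gamma)$ can be a power of the number of participants.
\item A single non-Shannon inequality in four variables, that of Zhang and Yeung \cite{ZY98}, suffices to produce this gap.
\end{enumerate}

Our proof uses special cases of inequalities of Madiman and Tetali \cite{MT10}. They expand a submodular function by the chain rule, retain the conditioning in each term, and average the terms with fractional weights. No monotonicity is needed, so the same argument serves for entropy, for entropy with a modular function subtracted, and for relative entropy. We use its classical singleton case in all three settings. The structure $\Gamma_L$ is a tree of identical gates, each containing the V\'amos matroid. We follow an averaged conditional mutual information down the tree. At a typical gate, either this information behaves like a secret shared among the inputs of the gate, in which case the V\'amos matroid enlarges it by a constant factor, or a much larger conditional mutual information is present elsewhere.

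Section~\ref{sec:ports} collects the tools and defines $\Gamma_L$. Section~\ref{sec:submod} proves an inequality for pairs of submodular functions, which accounts for the gain at one gate. Section~\ref{sec:restr} shows that a bounded function, after averaging, depends on the inputs of a deep gate essentially only through its output. These two results are combined in Section~\ref{sec:entropy} into an inequality for arbitrary joint distributions. Section~\ref{sec:ss} deduces Proposition~\ref{prop:main}, in a stronger form that allows imperfect schemes and other matroids, and Section~\ref{sec:dual} treats duality. Earlier work and the origins of the ideas used are described in Section~\ref{sec:hist}, and Section~\ref{sec:disc} lists what remains open.

\section{On Matroid Ports and Related Concepts}
\label{sec:ports}

We first recall the inequalities we need. Let $f$ be submodular on a finite ordered set $J$, with $f(\emptyset)=0$. Let $\gamma$ be a fractional partition of $J$, meaning that $\gamma(B)\geq0$ and $\sum_{B\ni j}\gamma(B)=1$ for every $j\in J$. Theorem~I of \cite{MT10} implies
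\[
\sum_B\gamma(B)f(B|J\setminus B)\leq f(J)\leq\sum_B\gamma(B)f(B|{<}B),
\]
where ${<}B$ is the set of elements preceding all of $B$. Only the classical case of singletons will be needed. There the upper bound is the chain rule, and we have
\begin{equation}\label{eq:mt}
\sum_{j\in J}f(j|J-j)\leq f(J)\leq\sum_{j\in J}f(j).
\end{equation}
This applies equally to $f(\cdot|C)$. The counterpart for relative entropy \cite[Corollary~VII]{MT10} implies that, when $Q$ is a product probability measure,
\begin{equation}\label{eq:mtD}
\sum_j D(P_j\|Q_j)\leq D(P\|Q),
\end{equation}
where $P_j$ and $Q_j$ are the marginals.

The distance between the two sides of \eqref{eq:mt} plays a central role.

\begin{definition}
Let $f$ be submodular on $V$, with $f(\emptyset)=0$. Its \emph{width} and its \emph{tight part} are
\begin{align*}
w(f)&=\max_{i\in V}\,[f(i)-f(i|V-i)],\\
f^\circ(B)&=f(B)-\sum_{i\in B}f(i|V-i).
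\end{align*}
\end{definition}

\begin{definition}
A set function $f$ is an \emph{entropy mixture} if $f-f(\emptyset)$ is a convex combination of functions of the form $B\mapsto H(Y_B)$. A matroid is \emph{almost entropic} if its rank function is a limit of functions of this last form.
\end{definition}

Entropy mixtures are closed under averaging and restriction. They are also closed under $f\mapsto f(\cdot|C)$, because a conditional entropy is an average of entropies. An entropy mixture with $f(\emptyset)=0$ satisfies every linear information inequality. In particular it is submodular, and for disjoint sets $a,b,c,d$ it satisfies the Zhang--Yeung inequality \cite{ZY98}:
\begin{multline}\label{eq:zy}
3f(ac)+3f(ad)+3f(cd)+f(bc)+f(bd)\\
\geq f(a)+2f(c)+2f(d)+f(ab)+4f(acd)+f(bcd).
\end{multline}
Here juxtaposition denotes union. Each of $a,b,c,d$ has the same total weight on the two sides, so $f^\circ$ satisfies \eqref{eq:zy} as well.

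From now on, $M$ is a matroid without loops or coloops on a nonempty set $V$. Its rank function is $r$, and $\rho=r(V)$. We write $\chi(B)=1$ if $r(B)=\rho$, and $\chi(B)=0$ otherwise.

\smallskip
\noindent\emph{Example:} In the V\'amos matroid, $V$ is the union of four disjoint pairs $a,b,c,d$. The five sets $ac,ad,cd,bc,bd$ have rank 3, and every other set $B$ has rank $\min\{|B|,4\}$.
\smallskip

\begin{definition}
Let $U=\{u_1,u_2,u_3,u_4\}$ be disjoint from $V$, and identify $V\cup U$ with $[s]$, where $s=|V|+4$. The \emph{score} of $A\subseteq[s]$ is $|A\cap U|+\chi(A\cap V)$. The \emph{gate} of $M$ accepts $A$ if its score is at least 3.
\end{definition}

Put $U_0=\{u_1,u_2\}$. For $B\subseteq V$, the gate accepts $B\cup U_0$ exactly when $\chi(B)=1$.

We regard the words in $[s]^t$ as the nodes at depth $t$ of a tree. The children of $v$ are the words $vj$, and $vA=\{vj:j\in A\}$.

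\begin{definition}
The access structure $\Gamma_t$ on $[s]^t$ is defined recursively. The only member of $\Gamma_0$ is the set consisting of the root. A set $B\subseteq[s]^{t+1}$ belongs to $\Gamma_{t+1}$ if
\[
\{v\in[s]^t:\text{ the gate accepts }\{j:vj\in B\}\}\in\Gamma_t.
\]
\end{definition}

For the V\'amos matroid $s=12$, and this is the family of Proposition~\ref{prop:main}.

\begin{lemma}\label{lem:port}
For $L\geq1$, $\Gamma_L$ is a port of a matroid $M_L$ on $s^L+1$ elements.
\end{lemma}

\begin{IEEEproof}
Suppose that two matroids without loops or coloops, with rank functions $r_1,r_2$, have just one element $e$ in common. Their 2-sum \cite[Section~7.1]{Oxl11} is a matroid on the remaining elements, again without loops or coloops. In it, the rank of $A_1\cup A_2$ is $r_1(A_1+e)+r_2(A_2)-1$ if $A_2$ spans $e$, and $r_1(A_1)+r_2(A_2)$ otherwise. Hence its port at an element $0$ of the first matroid is obtained from the port of the first matroid by substituting, for the participant $e$, the port of the second matroid at $e$.

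The sets with $\chi=1$ form the port of the free extension $M^+$ at its new element. The 3-out-of-5 threshold structure is a port of the uniform matroid $U_{3,6}$. Since $\Gamma_L$ is built from these two by repeated substitution, we may take for $M_L$ an iterated 2-sum of copies of $M^+$ and $U_{3,6}$.
\end{IEEEproof}

\begin{definition}
A pair $(A,i)$ is \emph{pivotal} if the gate rejects $A$ and accepts $A+i$. We call $A$ its \emph{lower set} and $A+i$ its \emph{upper set}. Let $N\leq s2^{s-1}$ be the number of pivotal pairs. For a uniformly random pivotal pair, let $\nu_0$ and $\nu_1$ be the laws of the lower and upper sets.
\end{definition}

The inputs in $U$ were added to obtain the next two properties.

\begin{lemma}\label{lem:piv}
Let $(A,i)$ be a uniformly random pivotal pair.
\begin{enumerate}
\item Given the lower set, or given the upper set, no value of $i$ has conditional probability above $1/2$.
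\item For every $B\subseteq V$, we have $\nu_{\chi(B)}(B\cup U_0)\geq2/N$.
\end{enumerate}
\end{lemma}

\begin{IEEEproof}
Adding an element raises the score by at most 1, so lower sets have score 2 and upper sets have score 3. Every set of score 2 omits at least two elements of $U$, and so is the lower set of at least two pivotal pairs. Every set of score 3 contains at least two elements of $U$, and so is the upper set of at least two pivotal pairs. Both claims follow, since $B\cup U_0$ has score $2+\chi(B)$.
\end{IEEEproof}

\section{An Inequality for Pairs of Submodular Functions}
\label{sec:submod}

Suppose two submodular functions differ by approximately $\lambda\chi$. We show that either the first has width noticeably larger than $\lambda$, or its tight part is close to $\lambda r$.

\begin{theorem}\label{thm:submod}
Let $f$ and $g$ be submodular on $V$, with $f(\emptyset)=0$. Suppose that for some real numbers $c_0,\lambda,\eps$,
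\begin{equation}\label{eq:close}
|f(B)-g(B)-c_0-\lambda\chi(B)|\leq\eps\quad\text{for all }B\subseteq V.
\end{equation}
Put $\mu=\lambda-4\eps$ and $w=w(f)$. Then $w\geq\mu$, and for every $B\subseteq V$,
\begin{multline}\label{eq:sandwich}
\mu\,r(B)\leq f^\circ(B)\leq w\,r(B)\\
+(|B|-r(B))(\rho-r(B)+1)(w-\mu).
\end{multline}
\end{theorem}

\begin{IEEEproof}
Subtracting the modular function $f-f^\circ$ from both $f$ and $g$ changes neither the hypotheses nor $w$. We may therefore assume $f=f^\circ$. Then $f(i|V-i)=0$, and by submodularity
\begin{equation}\label{eq:marg}
0\leq f(i|C)\leq w\quad\text{for all }i\notin C.
\end{equation}
Since $M$ has no coloops, $\chi(V-i)=\chi(V)$. Thus \eqref{eq:close} gives $g(i|C)\geq g(i|V-i)\geq-2\eps$. If $\chi(C)=0$ and $\chi(C+i)=1$, it follows that
\begin{equation}\label{eq:jump}
f(i|C)\geq g(i|C)+\lambda-2\eps\geq\mu.
\end{equation}
Such $C$ and $i$ exist, so $w\geq\mu$. If moreover $j\neq i$ and $\chi(C+j)=1$, then
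\[
f(i|C)-f(i|C+j)\geq g(i|C)-g(i|C+j)+\lambda-4\eps\geq\mu,
\]
and consequently
\begin{equation}\label{eq:dead}
f(i|C+j)\leq w-\mu.
\end{equation}

Let $J$ be a maximal independent subset of $B$. Extend it to a basis $J\cup E$ of $M$, where $E$ is disjoint from $B$ and $|E|=\rho-r(B)$. By \eqref{eq:marg}, \eqref{eq:mt}, submodularity and \eqref{eq:jump},
\[
f(B)\geq f(J)\geq\sum_{j\in J}f(j|(J\cup E)-j)\geq\mu\,r(B).
\]

For the upper bound, fix $i\in B\setminus J$. As $i$ is not a loop, there is $j\in J$ such that $(J\cup E)-j+i$ is a basis. Taking $C=(J\cup E)-j$ in \eqref{eq:dead} gives $f(i|J\cup E)\leq w-\mu$. For each $e\in E$, the set $(J\cup E)+i-e$ has rank $\rho-1$, and adding $e$ makes it spanning. So \eqref{eq:mt} and \eqref{eq:jump} give $f(E|J+i)\geq\mu|E|$, while \eqref{eq:marg} gives $f(E|J)\leq w|E|$. Expanding $f(E+i|J)$ by the chain rule in the two possible orders, we find
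\begin{align*}
f(i|J)&=f(i|J\cup E)+f(E|J)-f(E|J+i)\\
&\leq(|E|+1)(w-\mu).
\end{align*}
Finally, $f(B)\leq f(J)+\sum_{i\in B\setminus J}f(i|J)$ and $f(J)\leq w|J|$.
\end{IEEEproof}

\begin{corollary}[Gain at one gate]\label{cor:gain}
Suppose $M$ is not almost entropic. There is $\delta\in(0,1/4]$, depending only on $M$, such that
\[
w(f)\geq(1+\delta)(\lambda-4\eps)
\]
whenever the hypotheses of Theorem~\ref{thm:submod} hold and $f$ is an entropy mixture. For the V\'amos matroid, one may take $\delta=1/55$.
\end{corollary}

\begin{IEEEproof}
Consider first the V\'amos matroid, and apply \eqref{eq:zy} to $f^\circ$. Each set on the left has size 4 and rank 3, so its value is at most $5w-2\mu$ by \eqref{eq:sandwich}. The right side is at least $(2+4+4+4+16+4)\mu=34\mu$. Hence $11(5w-2\mu)\geq34\mu$, that is, $55w\geq56\mu$.

In general, the closure of the set of entropy functions is a convex cone \cite{ZY97}. There is therefore a linear functional $\ell$ that is nonnegative on entropy functions and has $\ell(r)<0$. By Chan's theorem \cite{Cha03}, a functional that is nonnegative on entropy functions is also nonnegative on their tight parts, so $\ell(f^\circ)\geq0$. By \eqref{eq:sandwich}, there is $c_1>0$, depending only on $M$ and $\ell$, with
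\[
0\leq\ell(f^\circ)\leq\mu\,\ell(r)+c_1(w-\mu).
\]
For $\mu\geq0$ this proves the claim with $\delta=\min\{1/4,-\ell(r)/c_1\}$. For $\mu<0$ the claim holds because $w\geq0$.
\end{IEEEproof}

\begin{remark}
No secret appears in Corollary~\ref{cor:gain}. We shall obtain $g$ from $f$ by conditioning on some other shares, whose entropy may be far larger than $\lambda$. Moreover, the conclusion concerns a mutual information between shares. Together, these two features allow the corollary to be iterated.
\end{remark}

\section{An Inequality for Random Restrictions}
\label{sec:restr}

We next show how \eqref{eq:close} arises from averaging. The tool is a consequence of \eqref{eq:mtD}.

\begin{lemma}\label{lem:cov}
Let $(Y_v)$ be a finite family of independent random variables with finite ranges, and let $\varphi$ be a function of them with values in $[0,R]$. For each $v$, let $E_v$ be an event determined by $Y_v$. If $(\pi_v)$ is a probability vector with all entries at most $\eta$, then
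\[
\sum_v\pi_v\,|\Cov(\varphi,\one_{E_v})|\leq R\sqrt{2\eta}.
\]
\end{lemma}

\begin{IEEEproof}
We may assume $R=1$. Let $Q$ be the joint law, and let $P$ have density $(1+\varphi)/(1+\E\varphi)\leq2$ with respect to $Q$. Then $D(P\|Q)\leq\log2<1$. Write $D_v=D(P_v\|Q_v)$. By Pinsker's inequality,
\[
|\Cov(\varphi,\one_{E_v})|=(1+\E\varphi)\,|P(E_v)-Q(E_v)|\leq\sqrt{2D_v}.
\]
By \eqref{eq:mtD}, $\sum_v\pi_vD_v\leq\eta$. Concavity of the square root finishes the proof.
\end{IEEEproof}

\begin{definition}
Choose independently, at each node $v$ of the tree, a uniformly random pivotal pair $(A_v,i_v)$. The \emph{lift} of $B\subseteq[s]^t$ is the random subset of $[s]^{t+1}$ given by
\[
TB=\{vi_v:v\in B\}\cup\bigcup_{v\in[s]^t}vA_v.
\]
We also write $\iota(v)=vi_v$.
\end{definition}

Thus the children of $v$ that lie in $TB$ form the upper set of the pair at $v$ if $v\in B$, and its lower set otherwise. For every choice of the pairs,
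\begin{equation}\label{eq:value}
TB\in\Gamma_{t+1}\iff B\in\Gamma_t.
\end{equation}
Also, $T^kB$ is the disjoint union of $\iota^k(B)$ and a set that does not depend on $B\subseteq[s]^t$, and $\iota^k$ is injective.

Fix $k\geq1$ and consider the tree of depth $k$ with root $o$. Starting at depth 0, put
\[
W_0=T^k\emptyset,\qquad W_1=T^k\{o\},\qquad p=\iota^{k-1}(o).
\]
Let $O$ be the set of members of $W_0$ that are not children of $p$. Then
\begin{equation}\label{eq:W}
W_0=O\cup pA_p,\qquad W_1=O\cup p(A_p+i_p).
\end{equation}
The node $p$ is determined by the pairs at depths less than $k-1$. The set $O$ is determined by these and by the pairs at the nodes of depth $k-1$ other than $p$. Hence $(A_p,i_p)$ is uniform and independent of $(p,O)$.

\begin{theorem}\label{thm:restr}
Let $\varphi$ be any function from the subsets of $[s]^k$ to $[0,R]$. For every $B\subseteq V$,
\[
\big|\E\varphi\big(O\cup p(B\cup U_0)\big)-\E\varphi(W_{\chi(B)})\big|\leq NR\,2^{-k/2}.
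\]
\end{theorem}

\begin{IEEEproof}
Put $\beta=\chi(B)$ and $A=B\cup U_0$. Let $F_0=\emptyset$ if $\beta=0$ and $F_0=\{o\}$ if $\beta=1$. Let $F_t=T^tF_0$, so that $F_k=W_\beta$. For $v\in[s]^{k-1}$, put $Y_v=\{j:vj\in W_\beta\}$.

Condition on $\mathcal F=(F_0,\ldots,F_{k-1})$. This amounts to prescribing, at each node of depth less than $k-1$, either the lower set or the upper set of its pair. The pairs therefore remain independent. The event $p=v$ specifies the index chosen at each of the $k-1$ proper ancestors of $v$, so Lemma~\ref{lem:piv} gives
\[
\pi_v:=\Pr(p=v\,|\,\mathcal F)\leq2^{-(k-1)}.
\]
Given $\mathcal F$, the variables $Y_v$ are independent of each other and of $p$, and they determine $W_\beta$. Furthermore, $p\in F_{k-1}$ exactly when $\beta=1$. So $Y_v$ has conditional law $\nu_\beta$ whenever $\pi_v>0$. It follows that
\begin{multline*}
\E\big[\varphi(W_\beta)\big(\one_{\{Y_p=A\}}-\nu_\beta(A)\big)\,\big|\,\mathcal F\big]\\
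=\sum_v\pi_v\Cov\big(\varphi(W_\beta),\one_{\{Y_v=A\}}\,\big|\,\mathcal F\big).
\end{multline*}
By Lemma~\ref{lem:cov}, the right side has absolute value at most $2R\,2^{-k/2}$. By \eqref{eq:W} and the independence noted after it, the expectation of the left side is
\[
\nu_\beta(A)\big[\E\varphi(O\cup pA)-\E\varphi(W_\beta)\big].
\]
It remains to use $\nu_\beta(A)\geq2/N$.
\end{IEEEproof}

\section{Entropy Inequalities}
\label{sec:entropy}

In this section $M$ is not almost entropic, $\delta$ is as in Corollary~\ref{cor:gain}, and $(X_v:v\in[s]^L)$ are arbitrary random variables with finite ranges. Put $K=\max_vH(X_v)$.

\subsection{Averaged Entropies}

For $1\leq t\leq L$ and $B\subseteq[s]^t$, define
\[
h_t(B)=\E\,H(X_{T^{L-t}B}).
\]
The entropy is computed for each fixed choice of the pivotal pairs, and the expectation is over that choice. By the description of $T^kB$ following \eqref{eq:value}, $h_t$ is an entropy mixture. Since the pairs at different depths are independent,
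\begin{equation}\label{eq:tower}
h_t(B)=\E\,h_{t+k}(T^kB)\quad\text{for }t+k\leq L.
\end{equation}
For disjoint $B,Z,C\subseteq[s]^t$, let
\[
I_t(B;Z|C)=h_t(B|C)-h_t(B|C\cup Z).
\]
This is an average of conditional mutual informations, so it is nonnegative, is symmetric in $B$ and $Z$, and obeys the chain rule.

\begin{definition}
For an integer $m\geq1$, let $\Lambda(t,m)$ be the maximum of $I_t(x;Z|C)$ over all nodes $x\in[s]^t$ and all disjoint sets $Z,C\subseteq[s]^t-x$ with $|Z|\leq s^m$.
\end{definition}

Each mutual information being averaged has a single variable $X_v$ as its first argument. Therefore
\begin{equation}\label{eq:triv}
0\leq\Lambda(t,m)\leq K.
\end{equation}

\subsection{Recursive Form}

\begin{theorem}[Recursive form]\label{thm:rec}
For all integers $t,m,k\geq1$ with $t+k\leq L$,
\begin{multline*}
(1+\delta)\Lambda(t,m)\leq\Lambda(t+k,1)\\
+5N\,2^{-k/2}s^m\,\Lambda(t+k,k).
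\end{multline*}
\end{theorem}

\begin{IEEEproof}
Choose $x,Z,C$ with $|Z|\leq s^m$ such that $\lambda:=I_t(x;Z|C)=\Lambda(t,m)$. Let $\mathcal D$ be the set of the $s^k$ descendants of $x$ at depth $t+k$. Define $W_0,W_1,p,O$ as in Section~\ref{sec:restr}, with $x$ as the root. Put
\[
C'=(T^kC)\setminus\mathcal D,\qquad Z'=\iota^k(Z).
\]
These two sets depend only on pairs outside the subtree of $x$, so they are independent of $(W_0,W_1,p,O)$. Define a deterministic function of $W\subseteq\mathcal D$ by
\[
\varphi(W)=\E\,I_{t+k}(Z';W|C').
\]

We first bound its range. For any ordering of $Z'$, the chain rule gives
\[
I_{t+k}(Z';W|C')=\sum_{z\in Z'}I_{t+k}(z;W|C'\cup Z'_{<z}),
\]
where $Z'_{<z}$ is the set of predecessors of $z$. There are at most $s^m$ terms, and $|W|\leq s^k$. Hence
\[
0\leq\varphi\leq R:=s^m\Lambda(t+k,k).
\]

Next, $T^kC=C'\cup W_0$ and $T^k(C+x)=C'\cup W_1$, and adjoining $Z$ to either argument adjoins $Z'$ to the result. So \eqref{eq:tower} and the chain rule give
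\begin{equation}\label{eq:lambda}
\lambda=\E\varphi(W_1)-\E\varphi(W_0).
\end{equation}

Now let $C''=C'\cup O\cup pU_0$, and for $B\subseteq V$ put
\begin{align*}
f(B)&=\E\,h_{t+k}(pB\,|\,C''),\\
g(B)&=\E\,h_{t+k}(pB\,|\,C''\cup Z').
\end{align*}
Both are entropy mixtures that vanish at $\emptyset$. By the chain rule and independence,
\begin{align*}
f(B)-g(B)&=\E\,I_{t+k}(Z';pB|C'')\\
&=\E\varphi\big(O\cup p(B\cup U_0)\big)-\E\varphi(O\cup pU_0).
\end{align*}
By \eqref{eq:lambda}, $\E\varphi(W_{\chi(B)})=\E\varphi(W_0)+\lambda\chi(B)$. Theorem~\ref{thm:restr} therefore shows that \eqref{eq:close} holds with
\[
c_0=\E\varphi(W_0)-\E\varphi(O\cup pU_0),\qquad\eps=NR\,2^{-k/2}.
\]
Corollary~\ref{cor:gain} and $\delta\leq1/4$ now yield $(1+\delta)\lambda\leq w(f)+5\eps$. Finally, for each $i\in V$,
\[
f(i)-f(i|V-i)=\E\,I_{t+k}\big(pi;\,p(V-i)\,\big|\,C''\big).
\]
As $|V-i|\leq s$, this gives $w(f)\leq\Lambda(t+k,1)$.
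\end{IEEEproof}

\subsection{Strong Form}

Choose a positive integer $q$ and a real number $\tau>1$ such that
\begin{equation}\label{eq:param}
\tau+5N\xi\leq1+\delta,\qquad\text{where }\xi=2^{-q/2}s\,\tau^q.
\end{equation}
For instance, $\tau=1+\delta/2$ is less than $\sqrt2$, and so works for all large $q$. Note that \eqref{eq:param} forces $\xi<1$.

\begin{theorem}[Strong form]\label{thm:strong}
For $1\leq t\leq L$ and $m\geq1$,
\[
\Lambda(t,m)\leq K\,\tau^{\,m-(L-t)/q}.
\]
\end{theorem}

\begin{IEEEproof}
We use downward induction on $t$, for all $m$ at once. If $L-t<qm$, the claim follows from \eqref{eq:triv}; this includes the case $t=L$. Otherwise put $k=qm$ and $\Theta=K\tau^{m-(L-t)/q}$. The induction hypothesis at depth $t+k$ says that $\Lambda(t+k,m')\leq\Theta\tau^{m'}$ for every $m'\geq1$. Thus
\begin{align*}
(1+\delta)\Lambda(t,m)
&\stackrel{(a)}{\leq}\Theta\big(\tau+5N\,2^{-qm/2}s^m\tau^{qm}\big)\\
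&=\Theta(\tau+5N\xi^m)\stackrel{(b)}{\leq}(1+\delta)\Theta,
\end{align*}
where (a) uses Theorem~\ref{thm:rec} with the cases $m'=1$ and $m'=k$ of the hypothesis, and (b) uses $\xi^m\leq\xi$ and \eqref{eq:param}.
\end{IEEEproof}

\begin{remark}
The parameter $m$ is what makes the final bound polynomial. If the error term of Theorem~\ref{thm:rec} were estimated by \eqref{eq:triv}, one gain of a constant factor would use up a number of levels of order $\log(K/\lambda)$. In the induction above, a large error term is itself a conditional mutual information, and it is amplified in its turn.
\end{remark}

\section{An Application to Secret Sharing}
\label{sec:ss}

Theorem~\ref{thm:strong} says that, for any joint distribution, the averaged dependence at the top of the tree is exponentially small compared with $K$. A secret sharing scheme forces that dependence to be at least $H(S)$.

\begin{corollary}[Share size]\label{cor:ss}
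Let $M$ be a matroid without loops or coloops that is not almost entropic, and let $q,\tau$ satisfy \eqref{eq:param}. Let $L\geq1$ and $n=s^L$. Suppose that $H(S|X_A)\leq e_1$ for all $A\in\Gamma_L$, and $I(S;X_A)\leq e_2$ for all $A\notin\Gamma_L$. Then
\[
\max_vH(X_v)\geq\tau^{-1-1/q}\,n^{\alpha}\,\big(H(S)-2e_1-e_2\big),
\]
where $\alpha=\log\tau/(q\log s)>0$. In particular,
\[
\sigma(\Gamma_L)\geq\tau^{-1-1/q}\,n^\alpha .
\]
\end{corollary}

\begin{IEEEproof}
At depth 1 we have $U_0\notin\Gamma_1$, whereas $U_0+u_3$ and $U_0+u_4$ belong to $\Gamma_1$. Fix the pivotal pairs, and put $C=T^{L-1}U_0$, $y=\iota^{L-1}(u_3)$ and $z=\iota^{L-1}(u_4)$. By \eqref{eq:value}, $C\notin\Gamma_L$, whereas $C+y$ and $C+z$ belong to $\Gamma_L$. Since $I(X_y;X_z|X_C,S)\geq0$,
\begin{align*}
I(X_y;X_z|X_C)&\geq I(S;X_y|X_C)-I(S;X_y|X_{C+z})\\
&\geq H(S|X_C)-H(S|X_{C+y})-H(S|X_{C+z})\\
&\geq H(S)-2e_1-e_2.
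\end{align*}
The average of the left side over the pairs is $I_1(u_3;u_4|U_0)\leq\Lambda(1,1)$. By Theorem~\ref{thm:strong}, this is at most $K\tau^{1+1/q}\tau^{-L/q}$, and $\tau^{L/q}=n^\alpha$.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Proposition~\ref{prop:main}]
Let $M$ be the V\'amos matroid, so that $s=12$, $\delta=1/55$ and $5N\leq60\cdot2^{11}<2^{17}$. Take $q=64$ and $\tau=65/64$. Then $\tau^q<3$, so $\xi<36\cdot2^{-32}<2^{-26}$, and
\[
\tau+5N\xi<1+\frac1{64}+\frac1{512}<1+\frac1{55}.
\]
Thus \eqref{eq:param} holds. Moreover $\tau^{-65/64}>0.98$, and
\[
\alpha=\frac{\log(65/64)}{64\log12}>\frac1{65\cdot64\cdot2.5}>\frac1{11000}.
\]
Lemma~\ref{lem:port} and Corollary~\ref{cor:ss} complete the proof.
\end{IEEEproof}

\begin{remark}
For this family, polynomial growth is the truth. Over a large field, take four generic concurrent lines in projective 3-space, two generic points on each, and a generic point for the secret. This gives an ideal linear scheme for the spanning sets of the V\'amos matroid other than $ab$. An independent 4-out-of-4 scheme serves $ab$. Composing with a 3-out-of-5 threshold scheme realizes the gate with ratio 2, and composing along the tree gives $\sigma(\Gamma_L)\leq2^L<n^{0.28}$.
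\end{remark}

\section{Duality}
\label{sec:dual}

Building on work of Kaced \cite{Kac18}, Csirmaz \cite{Csi21} constructed an almost entropic matroid whose dual is not almost entropic. Because Corollary~\ref{cor:ss} allows a general $M$, this failure of duality can be amplified.

\begin{corollary}\label{cor:dual}
There are constants $c,\alpha>0$ such that, for infinitely many $n$, some almost entropic matroid on $n+1$ elements has a dual with a port of information ratio at least $cn^\alpha$.
\end{corollary}

\begin{IEEEproof}
Choose $M$ such that $M^*$ is almost entropic and $M$ is not. Deleting loops and coloops preserves both properties. By Corollary~\ref{cor:ss}, it suffices to show that $M_L^*$ is almost entropic.

The class of almost entropic matroids contains the uniform matroids and is closed under direct sums. It is also closed under minors and principal extensions, that is, under adding a point freely to a flat \cite{Mat18}. A 2-sum is obtained from a direct sum by adding a point freely to the line through the two base points, contracting it, and deleting the base points. A free coextension is obtained by adding a coloop, adding a point freely to the line joining it to each old element, and deleting the old elements. So the class is closed under these two operations as well.

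Duality commutes with 2-sums, $U_{3,6}$ is self-dual, and $(M^+)^*$ is the free coextension of $M^*$. The construction in Lemma~\ref{lem:port} therefore shows that $M_L^*$ is almost entropic.
\end{IEEEproof}

Thus linear information inequalities can prove a polynomial lower bound for an access structure, while proving nothing above 1 for its dual.

\section{Historical Remarks}
\label{sec:hist}

After Seymour's theorem \cite{Sey92}, Beimel and Livne \cite{BL08} gave a quantitative bound for the V\'amos ports, which did not yet separate their information ratio from 1. That was achieved by Beimel, Livne and Padr\'o \cite{BLP08}, who used the Zhang--Yeung inequality to obtain $10/9$ for one of these ports. Their paper is the closest predecessor of ours. The V\'amos case of Corollary~\ref{cor:gain} is a variant of their argument, with a worse constant but in a form that can be iterated. Theorem~\ref{thm:submod} may be read as a stability version of the Brickell--Davenport theorem \cite{BD91}. The passage to the tight part is due to Chan \cite{Cha03} and to Mat\'u\v{s} and Csirmaz \cite{MC16}.

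The constants for small matroids were improved in \cite{Met11,FKMP20,GR19,BBFP21,BF24}, largely by linear programming with copy variables and related extensions. For the restricted class of linear schemes whose secret is one field element, counting arguments give large lower bounds for most ports \cite{Far20}. Those arguments do not bound $\sigma$.

For unrestricted access structures, Csirmaz \cite{Csi97} proved the lower bound $\Omega(n/\log n)$ and showed that $\kappa\leq n$. Williamson \cite{Wil26} recently obtained $\Omega(n)$. These bounds are derived from Shannon-type inequalities, which say nothing beyond 1 about matroid ports.

Several of our devices have antecedents in other areas. Blasiak, Kleinberg and Lubetzky \cite{BKL11} turned constant gaps arising from matroids into polynomial gaps for index coding, by means of lexicographic products. Their amplification rests on the supermultiplicativity of linear programming bounds; Theorems~\ref{thm:restr} and~\ref{thm:rec} take the place of that property here. Input distributions under which every gate of a read-once formula is on the verge of changing its value go back to work on randomized decision trees \cite{SW86}. Lemma~\ref{lem:cov} is a standard kind of level-one estimate, and our proof of it is modelled on the entropic proof of Chang's inequality in \cite{IMR14}.

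\section{Discussion}
\label{sec:disc}

We have not tried to optimize the exponent in Proposition~\ref{prop:main}. A better choice of gate, of the law of the pivotal pairs, or of the inequality used in Corollary~\ref{cor:gain} should increase it. The bound is far below linear, so it does not improve on \cite{Wil26} when all access structures are allowed. Whether matroid ports can require information ratio $\Omega(n)$ remains open.

The matroids $M_L$ are assembled from pieces of bounded size by 2-sums, and the proof depends on this tree structure. It gives no information about highly connected classes. In particular, we do not know whether the information ratio is bounded on the ports of sparse paving matroids.

\end{document}
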